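\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\J}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\BB}{\mathcal B}
\newcommand{\MM}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\Hv}{H^\vee}
\newcommand{\hv}{\mathfrak h^\vee}
\newcommand{\hd}{\mathfrak h^{\vee*}}
\newcommand{\vs}{\varsigma}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Gra}{\mathrm{Gra}}
\newcommand{\Sph}{\mathrm{Sph}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Rep}{\mathrm{Rep}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\RHom}{RHom}
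\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{The twisted Satake category in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $G(\C[[t]])$-equivariant derived category of twisted sheaves on the affine Grassmannian, with coefficients in any field, or in a principal ideal domain in which the order of the twist is invertible. It is monoidally equivalent to the category of coherent sheaves on the derived stack of local systems on the $2$-sphere for the twisted dual group. Loop rotation corresponds to rotation of the sphere. For the trivial twist this is a derived Satake equivalence over $\Z$. The description by the symmetric algebra of the dual Lie algebra follows in very good characteristic, and is false for $\mathrm{Spin}_{12}$ in characteristic $2$.
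\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and notation}

Fix a connected reductive group $G$ over $\C$, of dimension $d$, with opposite Borel subgroups $B=TU$ and $B^-$ and Weyl group $W$. Put $\OO=\C[[t]]$, $\K=\C((t))$ and $\Gr=G(\K)/G(\OO)$. Let $\det$ be the determinant line bundle of the adjoint representation, and $\Gra\to\Gr$ the associated $\Gm$-torsor.

The coefficient ring $k$ is a field or a principal ideal domain, and $\zeta\in k^\times$ has finite order $m$, with $m$ invertible in $k$. For a field the last condition is automatic. A \emph{twisted sheaf} on $\Gr$ is a sheaf on $\Gra$, in the classical topology, which is $\Gm$-equivariant against the local system with monodromy $\zeta$. Stalks and perversity are taken on $\Gr$. We study the stable $\infty$-category
$$\Sph=D^\zeta_{G(\OO)}(\Gra,k)$$
of equivariant constructible twisted complexes supported on finitely many orbits. It is monoidal under convolution, with unit $\delta$.

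Let $\kappa$ be the Killing form on $X_*(T)$, let $Q(\lambda)=\kappa(\lambda,\lambda)/2$, and for a root $\alpha$ let $N_\alpha$ be the order of $\zeta^{Q(\alpha^\vee)}$. The twisted dual group $\Hv$ is the split reductive group over $k$ with character lattice
$$X=\{\lambda\in X_*(T)\mid \kappa(\lambda,-)\in mX^*(T)\},$$
roots $N_\alpha\alpha^\vee$ and coroots $\alpha/N_\alpha$. It is the group $G_N^\vee$ of \cite{FL,Si}. We write $\hv$ for its Lie algebra, $H$ for its complex Langlands dual, $X^+$ for its dominant weights, and $\Rep$ for its representations on finitely generated $k$-modules.

Suppose first that $k$ is a field of characteristic zero. Finkelberg and Lysenko \cite{FL,Ly} identified the perverse heart of $\Sph$ with $\Rep$. Singh \cite{Si}, extending the case $\zeta=1$ due to Bezrukavnikov and Finkelberg \cite{BF}, obtained
\begin{equation}\label{linear}
\Sph\simeq D^{\Hv}_{perf}(\Sym(\hv[-2])),
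\end{equation}
and a version with loop rotation. The right side is the thick subcategory of equivariant dg-modules generated by the $V\otimes\Sym(\hv[-2])$. More recently Dhillon, Li, Yun and Zhu \cite{DLYZ} identified $\Sph$ monoidally with the untwisted category of $H$. Their structure theorem allows coefficients of characteristic other than $2$, and they deduce a spectral description in characteristic zero.

Less is available on the spectral side in positive characteristic, even for $\zeta=1$. Riche \cite{Ri} described a mixed variant of $\Sph$ under restrictions on the characteristic. Arinkin and Bezrukavnikov \cite{AB} announced, as work in progress, a description of the untwisted category by the stack below. I know of no written proof of it. I also recall work of J.~Taylor on \eqref{linear} for $\zeta=1$ with some primes excluded, which I have not been able to consult.

Cutting $S^2$ into two discs presents the derived stack of $\Hv$-local systems on it as
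$$\Loc=B\Hv\times_{\Hv/\Hv}B\Hv=(1\times_{\Hv}1)/\Hv .$$
The category $\Coh(\Loc)$ of bounded coherent complexes is monoidal under convolution. The circle acts on it by rotating the two discs. Let $i:B\Hv\to\Loc$ be the diagonal.

In what follows $z\in\Gm$ acts by $t\mapsto z^et$, and $S^1$ rotates the sphere at speed $e$. We take $e=2$. If $m$ is odd and $G$ has connected centre, $e=1$ is also allowed.

\begin{thm}\label{main}
For all $G$, $k$ and $\zeta$ as above there are $k$-linear monoidal equivalences
$$D^\zeta_{G(\OO)}(\Gra,k)\simeq\Coh(\Loc),$$
$$D^\zeta_{G(\OO)\rtimes\Gm}(\Gra,k)\simeq\Coh(\Loc)^{S^1}.$$
The first is $t$-exact and sends the perverse sheaf attached to $V\in\Rep$ to $i_*V$.
\end{thm}

The superscript denotes homotopy fixed points. No characteristic is excluded, and one may take $k=\Z$ and $\zeta=1$.

\begin{cor}\label{cor}
\begin{enumerate}
\item Both categories in Theorem \ref{main} are monoidally equivalent to the corresponding untwisted categories for $H$.
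\item Suppose there is a conjugation equivariant map $\Hv\to\hv$ sending $1$ to $0$, with differential the identity at $1$. Then \eqref{linear} holds over $k$.
\item If $G=\mathrm{Spin}_{12}$, $k=\mathbb F_2$ and $\zeta=1$, no equivalence \eqref{linear} sends $\delta$ to the free module of rank one.
\end{enumerate}
\end{cor}

A map as in (2) exists for $GL_n$ over any $k$, in characteristic zero, and for almost simple groups in very good characteristic \cite[\S9.3]{BR}. For $k=\C$, part (1) and \cite[Theorem 5]{BF} give back the description of the loop equivariant category by the graded enveloping algebra. I do not claim that description in positive characteristic. By (3), the group cannot in general be replaced by its Lie algebra.

\begin{rmk}
Ordinary loop rotation has monodromy $\zeta^{Q(\lambda)}=\pm1$ on the simple object labelled by $\lambda\in X^+$. Where the sign $-1$ occurs, a double cover is needed to make that object equivariant. If it never occurs and $2\in k^\times$, the categories for $e=1$ and $e=2$ coincide.
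\end{rmk}

\subsection{Outline of the proof}

The arguments of \cite{BF,Si} compute Ext algebras and then use purity to prove formality. By Corollary \ref{cor}(3) this cannot work in general. We construct the functor first instead.

In Section 2 we define a Whittaker sheaf $\W$ which generates a copy of $D^b(\Rep)$ under convolution. We transport this module category to a moduli stack of bundles on $\mathbb P^1$. There the Hecke operators at points of $\C^\times$ commute with the action of $\Sph$ at $0$, and this gives a monoidal functor $\Psi:\Sph\to\Coh(\Loc)$.

Let $\Xi\in\Sph$ be the average of $\W$. The theorem reduces to showing that, over a field, the cohomology of $\Psi(\Xi)$ is free of rank one over the exterior algebra $\Lambda$ of $\hd$. A monodromy calculation shows that no nonzero element of $\hd$ acts by zero on the whole image of $\Psi$. The monoidal structure then forces freeness. Artin vanishing confines $\Xi$ to perverse degrees $[-d,0]$, which leaves room for only one copy of $\Lambda$.

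\subsection{Acknowledgements}

The form of the answer for $\zeta=1$, and the idea of using the action on a Whittaker category, are due to Arinkin and Bezrukavnikov \cite{AB}. Campbell and Raskin \cite{CR} use that action in characteristic zero. The integration of Hecke operators is the spectral action of Nadler and Yun \cite{NY}; see \cite[Chapter X]{FS} for integral coefficients.

Sections 2.2 and 2.3 give a twisted form of the Casselman--Shalika theorem of \cite{BGMRR}, and borrow its cleanness and exactness argument. An untwisted Betti version is in \cite{Sa}, and twisted Whittaker categories in characteristic zero are studied in \cite{Ly2}. Section 2.4 uses the familiar Radon transform to the thick Grassmannian, a space which also serves in \cite{Si}. Corollary \ref{cor}(3) adapts Totaro's example for $\mathrm{Spin}_{11}$ \cite{To}.

\section{Whittaker sheaves}

We write $\mu\le\lambda$ if $\lambda-\mu$ is a sum of positive coroots of $G$. The half sums of positive roots and coroots of $G$ are $\rho$ and $\rho^\vee$. On an affine space we identify twisted and ordinary sheaves by trivializing $\det$.

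We will use Braden's theorem \cite{Br}. For a weakly $\Gm$-equivariant complex, it identifies two complexes on the fixed locus: the $!$-pushforward of the $*$-restriction to the repelling set, and the $*$-pushforward of the $!$-restriction to the attracting set. It applies to twisted sheaves on Schubert varieties. Indeed $\det$ is ample, so each fixed point has a stable affine neighbourhood on which an eigensection trivializes $\det$.

\subsection{Fiber functor}

The torus acts on the fibre of $\det$ at $t^\nu$ by $\pm\kappa(\nu,-)$. Each $1-\zeta^j$ is zero or a unit in $k$. Hence
\begin{equation}\label{stalk}
\text{a $T$-equivariant twisted complex has zero stalk at $t^\nu$ unless $\nu\in X$.}
\end{equation}
For $\lambda\in X^+$ the orbit $j_\lambda:\Gr^\lambda\to\Gr$ carries an equivariant twisted local system $\LL_\lambda$ of rank one. Put $\J_?(\lambda)={}^pH^0(j_{\lambda?}\LL_\lambda[\langle2\rho,\lambda\rangle])$ for $?=\,!,*$. Let $\PP$ be the heart of $\Sph$, let $S_\nu=U(\K)t^\nu$, and let $\omega_\nu=H_c^{\langle2\rho,\nu\rangle}(S_\nu,-)$.

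\begin{prop}\label{abelian}
After the usual change of signs in the fusion commutativity constraint, $\bigoplus\omega_\nu$ induces a tensor equivalence $\PP\simeq\Rep$. The sheaves $\J_!(\lambda)$ and $\J_*(\lambda)$ correspond to the Weyl and dual Weyl modules.
\end{prop}

\begin{proof}
For $m=1$ this is \cite{MV}. Over an algebraically closed field of characteristic zero it is \cite{FL} and \cite[Theorem 2.1]{Ly}. In general $k$ is an algebra over the cyclotomic ring $k_0=\Z[\zeta,1/m]$.

\emph{Step 1: the group scheme.} We use the Tannakian construction of \cite[\S\S3--11]{MV}, with $\bigoplus\omega_\nu$ in place of global cohomology. Its tensor structure is defined by fusion, as in \cite[\S3]{Ly}. The geometric inputs are the dimension estimates, hyperbolic localization, semismallness, local acyclicity, and the representability of weight functors by averaging from semi-infinite orbits. None of these is affected by the twist.

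The coefficients enter in \cite[\S\S8, 10]{MV}, through two facts. The first is that $\PP$ is semisimple over the fraction field of $k_0$, which follows from the case of characteristic zero. The second is that the weight spaces of $\J_!(\lambda)$ and $\J_*(\lambda)$ are free and commute with change of coefficients. Here
$$\omega_\nu(\J_!(\lambda))=H_c^{\rm top}(S_\nu\cap\Gr^\lambda,\LL_\lambda).$$
Each component contributes the coinvariants of a rank one local system whose monodromies are powers of $\zeta$. This is $k$ if the local system is generically trivial, and $0$ otherwise, because the nonzero $1-\zeta^j$ are units. The case of $\J_*$ is dual.

We obtain a flat affine group scheme $\HH$ over $k_0$ with $\PP=\Rep(\HH_k)$. It contains the split torus $T^\vee$ with characters $X$, and its generic fibre has the root datum of $\Hv$. It remains to show that $\HH$ is reductive.

\emph{Step 2: special fibres.} Let $\mathbb F$ be the algebraic closure of a residue field of $k_0$, of characteristic $p$. Let $H'$ be a finite type quotient of $\HH_{\mathbb F}$ in which $T^\vee$ embeds. It is a subquotient of the special fibre of a flat finite type model, so $\dim H'\le d$. It is connected: a representation of its component group has only the weight $0$, so it is supported at the base point and is trivial. Let $R$ be the reductive quotient of $H'_{\rm red}$.

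Characters of representations of $\HH_{\mathbb F}$ are $W$-invariant, since the $\J_!(\lambda)$ span the Grothendieck group. A high Frobenius twist of a representation of $R$ is a representation of $H'$. So the $T^\vee$-characters of representations of $R$ are $W$-invariant. Thus $s$ and $w(s)$ are conjugate in $R$ for all $s\in T^\vee$ and $w\in W$. As $T^\vee$ is irreducible, $w$ is induced by a single element of the Weyl group of $R$.

Apply this to the reflection in a root $\beta$ of $\Hv$. The centralizer of $(\ker\beta)^\circ$ in $R$ is then larger than that of $T^\vee$. Hence a positive and a negative multiple of $\beta$ are weights of $\mathrm{Lie}\,R$. It follows that $\dim R\ge d$, so $H'_{\rm red}$ is reductive of dimension $d$ with maximal torus $T^\vee$.

As $H'$ grows, the transition maps between these groups are isogenies restricting to the identity of $T^\vee$. They multiply roots by powers of $p$, so they are eventually isomorphisms. Therefore $(\HH_{\mathbb F})_{\rm red}$ is reductive of dimension $d$.

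\emph{Step 3: reductivity.} We use \cite[Theorem 1.2]{PY}. It concerns a flat affine group scheme over a discrete valuation ring whose generic fibre and reduced geometric special fibre are connected reductive of the same dimension. Such a group scheme is reductive, unless $p=2$ and the geometric generic fibre has a normal subgroup $SO_{2r+1}$. In our situation the exception requires that $m$ is odd and some root of $G$ lies in $2X^*(T)$.

To remove it, consider an isogeny $G_1\to G_2$ of degree prime to $m$. Since $\kappa(\lambda,-)$ lies in the root lattice, $X_{G_1}=X_{G_2}\cap X_*(T_1)$. So the kernel acts trivially on the weight spaces of any object of $\PP_{G_1}$, and hence on the object. Consequently
\begin{equation}\label{isog}
\PP_{G_1}=\{F\in\PP_{G_2}\text{ supported on }\Gr_{G_1}\}.
\end{equation}
Take $G_1=G$, and let $G_2$ be its quotient by the $2$-part of the centre of its derived group. The exception does not arise for $G_2$. By \eqref{isog} the group scheme for $G$ is a central quotient of that for $G_2$.

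So $\HH$ is reductive over every local ring of $k_0$. The sum of the $\J_*(\lambda)$ over a finite set of generators of $X^+$ is a faithful representation over each local ring, so $\HH$ is of finite type. Over $k$ its root spaces are free, whence $\HH_k\simeq\Hv$.

Finally, $\J_!(\lambda)$ and the Weyl module both corepresent $\omega_\lambda$ on objects with weights $\le\lambda$. The statement for $\J_*$ follows by duality.
\end{proof}

We write $S:D^b(\Rep)\to\Sph$ for the resulting $t$-exact monoidal functor. Its image generates $\Sph$ under cones, so $\Sph$ is rigid. The Weyl modules generate $D^b(\Rep)$ as a thick subcategory, and so do the dual Weyl modules. By Kempf vanishing, $R\Gamma(\Hv,k)=k$ and the other dual Weyl modules have no cohomology.

\subsection{Standard objects}

If $G$ is a torus, Propositions \ref{local}--\ref{global} below are immediate with $\W=\delta$. For the rest of Section 2 we assume that it is not.

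Let $\vs=\frac12\sum_{\alpha>0}N_\alpha\alpha^\vee$ be the half sum of the positive roots of $\Hv$. For simple $\alpha$ we have $\langle\alpha,\vs\rangle=N_\alpha$, so $\vs$ defines a coweight of the adjoint group. For $A\subset G(\K)$ put $A^\flat=t^{-\vs}At^\vs$. Let $K_1$ be the kernel of $G(\OO)\to G$, and set
$$I=(UK_1)^\flat,\qquad I^-=(B^-K_1)^\flat .$$
Let $\psi:I\to U\to\C$ be the sum of the simple root coordinates, and $I_0=\ker\psi$. For $\mu\in X_*(T)$ put
$$O_\mu=It^\mu,\qquad O_\mu^0=I_0t^\mu,\qquad C_\mu=I^-t^\mu,\qquad Y_\mu=G(\OO)^\flat t^\mu .$$
Multiplication by $t^\vs$ turns these into the usual orbits through $t^{\mu+\vs}$. In particular $Y_\mu$ depends only on the orbit of $\mu$ under $w\bullet\mu=w(\mu+\vs)-\vs$. This action preserves $X$.

Call $\mu$ \emph{relevant} if $\mu+\vs$ is strictly dominant. Then $\psi$ descends to a function on the affine space $O_\mu$, with zero set $O^0_\mu$, and
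$$\dim O_\mu=n+\langle2\rho,\mu\rangle,\qquad n=\dim O_0 .$$
If $\mu$ is not relevant, $O_\mu^0=O_\mu$. Since $\langle\alpha,X\rangle\subset N_\alpha\Z$, \emph{an element of $X$ is relevant if and only if it is dominant}.

For $\lambda\in X^+$ let $\Delta_\lambda$ and $\nabla_\lambda$ be the $!$- and $*$-extensions of the constant perverse sheaf on $O^0_\lambda$. Call a constructible complex \emph{negligible} if it is $I$-equivariant. This property is preserved by cones, perverse cohomology, subquotients and right convolution. An $I_0$-equivariant complex is negligible exactly when it is constant on each relevant orbit.

\begin{lem}\label{clean}
The map $\Delta_0\to\nabla_0$ has negligible cone. If $k$ is a field and $F\in\PP$, then ${}^pH^j(\Delta_0*F)$ is negligible for $j\ne0$.
\end{lem}

\begin{proof}
We must show that $\nabla_0$ has zero stalks on $O_\mu$ for relevant $\mu<0$. Let $\nabla^-$ be the $*$-extension of the constant sheaf on $C_0$. It is $T$-equivariant and constructible along $I^-$-orbits. By \eqref{stalk} its stalks vanish off $\bigcup_{\beta\in X}C_\beta$.

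Now $\nabla_0$ is a direct image under the proper map $G^\flat\times^{B^{-\flat}}\overline{C_0}\to\Gr$. Locally over the flag variety, the complex upstairs is the external product of a complex on the flag variety with $\nabla^-$. So the stalks of $\nabla_0$ vanish off $\bigcup_{\beta\in X}Y_\beta$. A relevant $\mu$ with $O_\mu$ in this union lies in $X$. It is therefore dominant, which excludes $\mu<0$.

The convolution map $O_0^0\,\tilde\times\,\Gr\to\Gr$ is affine. Hence $\Delta_0*F\in{}^pD^{\ge0}$ and $\nabla_0*F\in{}^pD^{\le0}$, and the second claim follows from the first.
\end{proof}

\begin{prop}\label{CS}
For $\lambda\in X^+$ there are maps with negligible cone
$$\Delta_\lambda\to\Delta_0*\J_!(\lambda),\qquad \nabla_0*\J_*(\lambda)\to\nabla_\lambda .$$
\end{prop}

\begin{proof}
The second map is Verdier dual to the first for $\zeta^{-1}$. The convolution map $\overline{Y_0}\,\tilde\times\,\overline{\Gr^\lambda}\to\overline{Y_\lambda}$ is an isomorphism over the open orbit $O_\lambda$. So $\Delta_0*\J_!(\lambda)$ agrees with $\Delta_\lambda$ there, and adjunction gives the first map.

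On a relevant orbit its cone is pulled back by $\psi$ from a complex on $\C$ which is smooth off $0$. Such a complex is constant if and only if its vanishing cycles are zero. This can be tested over the residue fields of $k$, so assume that $k$ is a field. By Lemma \ref{clean} it suffices to show that
$$f:\Delta_\lambda\to{}^pH^0(\Delta_0*\J_!(\lambda))$$
has negligible cokernel and kernel.

\emph{The cokernel.} Put $D=\Delta_0*j_{\lambda!}\LL_\lambda[\langle2\rho,\lambda\rangle]$. By Lemma \ref{clean}, ${}^pH^0D$ is the target of $f$ up to negligible sheaves. Filtering by orbits, it suffices to show that $D|_{O_\mu}\in{}^pD^{\le-1}$ for relevant $\mu\ne\lambda$.

Let $\lambda^*=-w_0\lambda$, and put
$$Z_c=\{x\in O_0\mid \psi(x)=c,\ t^{-\mu}x\in\Gr^{\lambda^*}\}.$$
Via $t^{-\mu}$ these sets lie in $S_{-\mu}\cap\Gr^{\lambda^*}$, which has pure dimension $r=\langle\rho,\lambda-\mu\rangle$. The stalks of $D$ on $O_\mu$ are the complexes
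$$R\Gamma_c(Z_c,\LL)[2r+\dim O_\mu-1],$$
where $c=0$ corresponds to $O_\mu^0$. Here $\LL$ is the equivariant $\zeta^{-1}$-twisted local system on $\Gr^{\lambda^*}$, read in the trivialization of $\det$ on $S_{-\mu}$.

The cocharacter $2\rho^\vee$ permutes the $Z_c$ with $c\ne0$ transitively. So they have dimension at most $r-1$, which is the bound we need there. It remains to exclude an $r$-dimensional component $Z$ of $Z_0$ on which $\LL$ is generically trivial.

Such a $Z$ is dense in a component of $S_{-\mu}\cap\Gr^{\lambda^*}$, and this component is $T$-stable. By \eqref{stalk} we have $\mu\in X$, so $\mu$ is dominant. Let $\alpha$ be a simple root, $M$ the corresponding Levi subgroup, and $P\supset B$ its parabolic. The projection $q:\Gr_P\to\Gr_M$ sends a generic point of $Z$ to $t^{-\mu}x_\alpha(g)$, where $g\in\K/\OO$ has a pole of some order $\varepsilon_\alpha\ge0$. This point lies in $M(\OO)t^\nu$, where $\nu=-\mu-\varepsilon_\alpha\alpha^\vee$.

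On $O_0$ the pole order is at most $N_\alpha$, and $\psi$ is the sum over simple $\alpha$ of the coefficients of $t^{-N_\alpha}$. These summands have distinct $T$-weights, so each vanishes on $Z$. Thus $\varepsilon_\alpha<N_\alpha$.

We claim that $N_\alpha$ divides $\varepsilon_\alpha$. The map $q$ is $M(\OO)$-equivariant, the stabilizer of $t^\nu$ is connected, and $\det$ on $\Gr_P$ is pulled back from $\Gr_M$. So $Z$ is generically the restriction to $q(S_{-\mu})$ of a homogeneous fibration over $M(\OO)t^\nu$ with smooth connected fibres. The local system $\LL$ is constant on these fibres. It therefore descends to a twisted local system $\LL'$ on $M(\OO)t^\nu$, which is trivial on the intersection with $q(S_{-\mu})$.

If $\varepsilon_\alpha>0$, the points $t^{-\mu}x_\alpha(ct^{-\varepsilon_\alpha})$, $c\in\C$, close up to a projective line joining $t^{-\mu}$ to $t^\nu$. Its part $c\ne0$ lies in $M(\OO)t^\nu$, and its part $c\ne\infty$ lies in $q(S_{-\mu})$. Hence $\LL'$ extends to a rank one twisted local system on the whole line, and $m$ divides the degree of $\det$ on it. Comparing $T$-weights at the two ends shows that this degree is $\pm\varepsilon_\alpha Q(\alpha^\vee)$. This proves the claim.

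So every $\varepsilon_\alpha$ is zero. By \cite{BG}, the components of the sets $S_\beta\cap\Gr^{\lambda^*}$ form the crystal of the irreducible representation of highest weight $\lambda^*$ of the ordinary dual group. In it, the $\alpha$-string through $Z$ has lowest weight $-\mu-\varepsilon_\alpha\alpha^\vee$. Thus $Z$ is the lowest element of the crystal, and $\mu=\lambda$, a contradiction.

\emph{The kernel.} Let $\chi(A)$ be the function of stalkwise Euler characteristics of $A$. Write $\equiv$ for equality of constructible functions modulo $I$-invariant ones. Let $\Av$ be integration over $U^\flat\cap I_0$ with respect to the Euler characteristic. For relevant $\mu$ we have $\Av(1_{C_\mu})=1_{O_\mu^0}$.

For a simple root $\alpha$, the set $C_\beta\cup C_{s_\alpha\bullet\beta}$ is stable under $U_\alpha^\flat$. So the average of its characteristic function is $I$-invariant. Therefore $\Av(1_{C_{w\bullet\beta}})\equiv(-1)^{\ell(w)}\Av(1_{C_\beta})$, and $\Av(1_{C_\beta})\equiv0$ if $\beta+\vs$ is singular.

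Let $V$ be the Weyl module of highest weight $\lambda$. By localization to $T$-fixed points, both $\chi(\J_!(\lambda))$ and $1_{C_0}*\chi(\J_!(\lambda))$ take the value $(-1)^{\langle2\rho,\lambda\rangle}\dim V_\beta$ at $t^\beta$. The second function is $I^-$-invariant. Weyl's character formula for $\Hv$ now gives
$$\chi(\Delta_0*\J_!(\lambda))=(-1)^{\dim O^0_\lambda}\sum_\beta\dim V_\beta\,\Av(1_{C_\beta})\equiv(-1)^{\dim O^0_\lambda}\Av(1_{C_\lambda})=\chi(\Delta_\lambda).$$
Hence $\chi(\ker f)\equiv0$.

A non-negligible composition factor of $\ker f$ is the intermediate extension, from a relevant $O_\mu$, of the shifted pullback of a simple nonconstant perverse sheaf on $\C$ smooth off $0$. Suppose one exists, and choose $\mu$ maximal. Consider the value of $\chi$ at $t^\mu$ minus its value at a general point of $O_\mu$. This is nonzero, of sign $(-1)^{\dim O_\mu^0}$, for each non-negligible factor attached to $\mu$. It is zero for every other factor. This contradicts $\chi(\ker f)\equiv0$.
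\end{proof}

\subsection{The sheaves $\W$ and $\Xi$}

Let $\W$ be the constant sheaf on the half-space $\{x\in O_0\mid\re\psi(x)\ge0\}$, extended by zero to $\Gr$. We regard it as an object of the category of all twisted sheaves on $\Gr$. It is $I_0$-equivariant, and $\RHom(\W,\W)=k$.

Fix a simple root $\alpha$ and identify $U_\alpha^\flat$ with $\C$ by $\psi$. Let $E$ be left $!$-convolution with the constant sheaf on the half-plane $\{\re\ge0\}\subset U^\flat_\alpha$. It commutes with right convolution, and $E\Delta_0=\W[n-1]$. A closed half-space has no compactly supported cohomology, so both $E$ and $\RHom(\W,-)$ kill negligible complexes. Lemma \ref{clean} and Proposition \ref{CS} give
\begin{equation}\label{Wconv}
\W*\J_!(\lambda)\simeq E\Delta_\lambda[1-n],\qquad \W*\J_*(\lambda)\simeq E\nabla_\lambda[1-n].
\end{equation}

\begin{prop}\label{local}
The functor $V\mapsto\W*SV$ is fully faithful on $D^b(\Rep)$. Its image contains $\W*F$ for every $F\in\Sph$.
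\end{prop}

\begin{proof}
By duality and generation it suffices to compare maps from Weyl modules to $k$. For $\lambda\ne0$ in $X^+$, the complex $\W*\J_!(\lambda)$ is extended by zero from $O_\lambda$, which does not meet $\overline{O_0}$. So $\RHom(\W*\J_!(\lambda),\W)=0$, as required. The image is then closed under cones, which gives the second claim.
\end{proof}

\begin{prop}\label{Xi}
There is a map $u:\Xi\to\delta$ in $\Sph$, compatible with change of coefficients, with the following properties.
\begin{enumerate}
\item $\RHom(\Xi,\delta)=k\cdot u$, and $\RHom(\Xi,\J_*(\lambda))=0$ for $\lambda\ne0$.
\item $\Xi\in{}^pD^{\le0}$, and ${}^pH^0(u)$ is an isomorphism.
\item For each $F\in\Sph$ there is $V\in D^b(\Rep)$ with $\Xi*F\simeq\Xi*SV$.
\item If $k$ is a field, then $\Xi\in{}^pD^{\ge-d}$.
\end{enumerate}
\end{prop}

\begin{proof}
The stabilizer $J=I\cap G(\OO)$ of the base point is pro-unipotent and lies in $I_0$. Conjugation by $t^\vs$ preserves relative dimensions of lattices in $\mathfrak g(\K)$. So $b=\dim G(\OO)/J$ equals $n+\dim B$. Let $a:Z=G(\OO)\times^JO_0\to\Gr$ be the action map, and put
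$$\Xi=a_!(k\,\tilde\boxtimes\,\W)[2b].$$
It is equivariant with perfect stalks, so it lies in $\Sph$. By adjunction
$$\RHom_{\Sph}(\Xi,F)=\RHom_{\Gr}(\W,F).$$
For $F=\delta$ this is $k$, and we let $u$ be the generator.

The complex $\nabla_0*F[1-n]$ is the $*$-average of $F$ from $J$ to $I_0$. Since $\W$ is $I_0$-equivariant, Proposition \ref{CS} gives
$$\RHom(\W,\J_*(\lambda))=\RHom(\W,\nabla_0*\J_*(\lambda))[1-n]=\RHom(\W,\nabla_\lambda)[1-n].$$
This is zero for $\lambda\ne0$, proving (1). It follows that $u$ induces $R\Gamma(\Hv,V)\simeq\RHom(\Xi,SV)$ for all $V$. Taking $V$ in the heart gives (2).

By rigidity $\Xi*F$ corepresents $\RHom(\W*F,-)$ on $\Sph$. So (3) follows from Proposition \ref{local}.

For (4), let $A$ be the $!$-pushforward under $(a,\psi):Z\to\Gr\times\C$ of the perverse twisted local system $(k\,\tilde\boxtimes\,k)[b+n]$. Choose an Iwahori subgroup $I'\subset G(\OO)$ containing $J$. Homogeneous spaces of connected solvable groups are affine, so $Z\to G(\OO)/I'$ is an affine morphism. Thus $(a,\psi)$ is an affine morphism followed by the projection $G/B\times\Gr\times\C\to\Gr\times\C$. Artin vanishing gives $A\in{}^pD^{\ge-\dim G/B}$.

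The action $(g,x)\mapsto(gs^{-1},sx)$ of $s=(2\rho^\vee)(z)$ fixes $a$ and scales $\psi$ by $z^2$. So $A$ is monodromic along $\C$. On monodromic complexes the functor $A\mapsto\mathrm{pr}_!(A\otimes k_{\re\ge0})$ is $t$-exact. Indeed, it is the restriction to $\Gr\times\{-1\}$ of the Fourier--Sato transform, whose shift by $[1]$ preserves perversity \cite[\S10.3]{KS}. Since
$$\Xi=\mathrm{pr}_!(A\otimes k_{\re\ge0})[\dim B],$$
we obtain (4).
\end{proof}

\subsection{Comparison with the thick Grassmannian}

Let $K^-$ be the conjugate $t^{-\vs}\ker(G[[t^{-1}]]\to G)\,t^\vs$, and put
$$\BB=K^-\backslash G((t^{-1}))/G[t].$$
This is a stack of $G$-bundles on $\mathbb P^1$ with level structure at $\infty$. It carries the line bundle $\det$, an action of $G^\flat$, and Hecke correspondences at all points of $\C$. The category $\Sph$ acts on its twisted sheaves by modifications at $0$. Let $\pi:\Gr=G[t^{\pm1}]/G[t]\to\BB$ be the natural map. Then $\pi_!$ commutes with $E$ and with the action of $\Sph$. Put $\W'=\pi_!\W$.

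\begin{prop}\label{global}
The functor $V\mapsto\W'*SV$ is fully faithful on $D^b(\Rep)$. Its image $\MM$ is stable under $\Sph$, and the objects of $\MM$ are equivariant for translations of $\mathbb P^1$.
\end{prop}

\begin{proof}
Let $\Gm$ act on $\Gr$ by loop rotation conjugated by $t^{-\vs}$. The fixed components are the partial flag varieties $F_\mu=G^\flat t^\mu$ with $\mu+\vs$ dominant. The attracting set of $F_\mu$ is $Y_\mu$. By the Birkhoff decomposition $\BB$ is a union of strata $\BB_\mu$, and the closure of $\BB_\mu$ involves only $\mu'\ge\mu$. Each $\BB_\mu$ is a gerbe over $F_\mu$ with unipotent stabilizers, and $\pi^{-1}\BB_\mu$ is the repelling set of $F_\mu$.

The stalk of $\pi_!\nabla_\lambda$ over $y\in F_\mu$ is therefore, up to shift, the compactly supported cohomology of $\nabla_\lambda$ on the repelling set of $y$. For $\mu\ne\lambda$ the $!$-restriction of $\nabla_\lambda$ to $Y_\mu$ is zero, so this stalk vanishes by Braden's theorem. By \eqref{Wconv}, $\W'*\J_*(\lambda)$ is extended by zero from $\BB_\lambda$.

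For $\lambda\ne0$ the closure of $\BB_\lambda$ misses $\BB_0$, so $\RHom(\W',\W'*\J_*(\lambda))=0$. Unipotent groups are contractible, so sheaves on $\BB_\mu$ are the same as sheaves on $F_\mu$. Since $\pi^{-1}\BB_0\cap\overline{Y_0}=F_0$, the restriction of $\W'$ to $\BB_0$ is a shift of the constant sheaf on a half-space in the big cell of $F_0$. Hence $\RHom(\W',\W')=k$. The first two claims follow as in Proposition \ref{local}.

The translation $t\mapsto t+x$ multiplies $t^\vs$ by $(1+x/t)^\vs$. So it normalizes $K^-$, and its action on $\BB$ commutes with $G^\flat$. It therefore acts trivially on each $F_\mu$, and the generators $\W'*\J_*(\lambda)$ are equivariant. Equivariance under the contractible group $\C$ passes to cones and summands.
\end{proof}

\section{Monodromy and the derived category}

\subsection{The functor}

Let $\RR$ be the ind-completion of $D^b(\Rep)$. For a space $Y$, let $\RR^{\otimes Y}$ be the colimit of the constant diagram $\RR$ over $Y$, in presentable $k$-linear symmetric monoidal categories. The space $Y$ is the sifted colimit of the finite sets mapping to it, and forgetting the symmetry preserves sifted colimits. So an action of $\RR^{\otimes Y}$ is the same as a family of actions of $\RR^{\otimes A}$, parametrized by $Y^A$ and natural in the finite set $A$.

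Put $\CC=\RR^{\otimes\C^\times}$. It acts on $\RR=\RR^{\otimes\C}$. Let $\mathcal A=k\otimes^L_{k[\Hv]}k$. Objects of $\Coh(\Loc)$ are the $\mathcal A$-modules in $D^b(\Rep)$, and $H^*(\mathcal A)$ is the exterior algebra $\Lambda$ on $\hd$ placed in degree $-1$.

\begin{lem}\label{End}
The monoidal category of continuous $\CC$-linear endofunctors $\Theta$ of $\RR$ with $\Theta(k)\in D^b(\Rep)$ is $\Coh(\Loc)$, compatibly with rotation. The complex of representations underlying $\Theta$ is $\Theta(k)$.
\end{lem}

\begin{proof}
The category $\RR\otimes\RR$ is the analogue of $\RR$ for $\Hv\times\Hv$. The right adjoint of $\RR\otimes\RR\to\RR$ sends $k$ to $k[\Hv]$. By rigidity and Barr--Beck, $\RR$ is the category of modules over this algebra. Hence $\CC=\RR\otimes_{\RR\otimes\RR}\RR$ is the category of $k[\Hv]$-modules in $\RR$, for the conjugation action.

The $\CC$-module $\RR$ is the category of modules over the algebra $k\in\CC$ given by evaluation at $1$. So its endofunctors are the $k$-bimodules in $\CC$. These are the modules over $k\otimes_{k[\Hv]}k$, with the tensor product formed in $\RR$.

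The natural functor $\CC\to\QCoh(\Hv/\Hv)$ commutes with rotation, and induces a monoidal functor from these bimodules to $\QCoh(\Loc)$. The algebra formed in $\RR$ need not be compact. However, it is connective and has the same truncations as $\mathcal A$, because $\RR\to\QCoh(B\Hv)$ is $t$-exact and is an equivalence on bounded below objects. The two algebras therefore have the same bounded modules.
\end{proof}

For $V\in\Rep$ free over $k$, let $(SV)_x$ be $SV$ placed at a variable point $x\in\C$. Given such representations $V_a$, $a\in A$, the convolution of the $(SV_a)_{x_a}$ is a Hecke kernel over $\C^A$. It is locally acyclic and fibrewise perverse. By fusion, with the signs of Proposition \ref{abelian}, these kernels form monoidal functors which are exact in each variable and natural in $A$. They take values in ordinary categories, so no higher coherences have to be chosen. They extend to $D^b(\Rep)^{\otimes A}$ and act on twisted sheaves on $\BB\times\C^A$, as in \cite{NY}.

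Translation conjugates the Hecke operator at $x$ into the one at $0$. By Proposition \ref{global}, for $M\in\MM$ the family $M*(SV)_x$ is therefore constant in $x$, with value $M*SV$. Iterating, all the kernels preserve locally constant families of objects of $\MM$. This gives an action of $\RR^{\otimes\C}=\RR$ on $\mathrm{Ind}\,\MM$, which is free on the generator $\W'$.

Over $(\C^\times)^A$, the Hecke stack for the points $x_a$ and $0$ factorizes, together with $\det$. So there the operators commute with $\Sph$, naturally in $A$. Thus $\Sph$ acts on $\mathrm{Ind}\,\MM=\RR$ by $\CC$-linear functors. Lemma \ref{End} gives a monoidal functor
$$\Psi:\Sph\to\Coh(\Loc).$$
(The action is on the right, and we reverse the order by exchanging the two discs.) The construction commutes with change of coefficients.

The complex $\Phi(F)$ underlying $\Psi(F)$ is determined by $\W'*F\simeq\W'*S\Phi(F)$, so $\Phi S=\mathrm{id}$. The heart of $\Coh(\Loc)$ is $\Rep$. Hence $\Psi$ is $t$-exact and is an equivalence on hearts. By the universal property of the bounded derived $\infty$-category, $\Psi S\simeq i_*$.

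The functor $\Psi$ is equivariant for rotation. To see this, let $z\in\Gm$ act on $\BB$ by $t\mapsto z^et$, followed by left multiplication by $(e\vs)(z)\in T$. For $e=1$ we replace $\vs$ here by a lift to $X_*(T)$ of its image in the adjoint group. The second factor commutes with all Hecke operators. The composite fixes $F_0$ pointwise and acts trivially on $\det$ at the base point, so $\W'$ is equivariant. The rotation monodromy of $SV$ acts on the $\nu$-weight space by $\zeta^{\pm eQ(\nu)}=1$. So the kernels are equivariant, and uniquely so because they are perverse. All the data defining $\Psi$ are thus equivariant, with $z$ acting on $\C$ by $z^e$.

\subsection{Freeness}

In this subsection and the next, $k$ is a field. For $F\in\Sph$ put $N(F)=H^*(\Psi F)$. It is the sum of the representations attached to the perverse cohomology sheaves of $F$, and it is an $\Hv$-equivariant graded $\Lambda$-module.

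The group structure of $1\times_{\Hv}1$ makes $\Lambda$ a graded Hopf algebra, in which $\hd$ is primitive for reasons of degree. Since $\Psi$ is monoidal, $N(F*F')=N(F)\otimes N(F')$ as $\Lambda$-modules. Let $\mathfrak a\subset\hd$ be the subrepresentation of elements which act by zero on every $N(F)$.

\begin{lem}\label{free}
If $\mathfrak a=0$, then $N(\Xi)$ is free over $\Lambda$ on one generator of degree $0$.
\end{lem}

\begin{proof}
Let $\xi_1,\dots,\xi_d$ be a basis of $\hd$. For a finite dimensional graded $\Lambda$-module $N$, let $r(N)$ be the rank of $\xi_1\cdots\xi_d$ on $N$. Since $\Lambda$ is local and self-injective, $N=N_f\oplus N_0$, where $N_f$ is free of rank $r(N)$ and $r(N_0)=0$. The tensor product of a free module with any module is free.

By taking direct sums, choose $F_0$ such that the $\xi_j$ act on $N(F_0)$ by linearly independent operators. The component of multidegree $(-1,\dots,-1)$ of $\xi_1\cdots\xi_d$ on $N(F_0)^{\otimes d}$ is
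$$\sum_{\sigma\in S_d}\pm\,\xi_{\sigma(1)}\otimes\dots\otimes\xi_{\sigma(d)}\ne0 .$$
So $N'=N(F_0^{*d})$ has $r(N')>0$.

Let $N=N(\Xi)$. By Proposition \ref{Xi}(3), $N\otimes N'\simeq N\otimes N(SV)$ for some $V$. As $\Psi S=i_*$, the space $\hd$ acts by zero on $N(SV)$. Thus $N\otimes N'$ is a sum of $\dim N'$ shifted copies of $N$. Splitting off free summands gives
$$r(N)\dim N'=r(N\otimes N')\ge r(N)\dim N'+r(N')\dim N_0 .$$
Hence $N_0=0$, and $N$ is free.

By Proposition \ref{Xi}(2) and (4), $N$ lies in degrees $[-d,0]$ and is one-dimensional in degree $0$. Since $\Lambda$ reaches degree $-d$, every generator has degree $0$, and there is exactly one.
\end{proof}

\subsection{Monodromy}

We now compute the action of $\hd$ geometrically. Let $V\in\Rep$ and $F\in\Sph$. On the local Hecke stack for the two points $0$ and $x\in\C$, consider
$$P_1=(SV)_x*F,\qquad P_2=F*(SV)_x .$$
Both are locally acyclic over $\C$. Over $j:\C^\times\to\C$, factorization gives an isomorphism $c:j^*P_1\simeq j^*P_2$. It extends to a map $P_1\to j_*j^*P_2=P_2\otimes j_*k$. The fibre of this map at $x=0$ has two components, corresponding to $H^0$ and $H^1$ of $\C^\times$:
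$$\sigma:SV*F\to F*SV,\qquad \eta:SV*F\to F*SV[-1].$$

\begin{lem}\label{tau}
The map $\sigma$ is an isomorphism. On $N(SV*F)=V\otimes N(F)$, the map $\tau_{V,F}=\sigma^{-1}\eta$ acts as $\pm\sum_a e_a\otimes\xi_a$, where $(e_a)$ and $(\xi_a)$ are dual bases of $\hv$ and $\hd$.
\end{lem}

\begin{proof}
Let $\Theta$ be the endofunctor of $\RR$ defined by $F$. The objects $V_x\in\CC$ form a local system on $\C^\times$. The $\CC$-linearity of $\Theta$ gives an isomorphism $\Theta(V_x\cdot k)\simeq V_x\cdot\Theta(k)$ between two local systems on $\C^\times$, both of which extend to $\C$. By construction it is obtained by letting $c$ act on $\W'$. Acting on $\W'$ commutes with restriction to $x=0$ and with tensoring by $j_*k$. So the components of this isomorphism along $H^0(\C^\times)$ and $H^1(\C^\times)$ are $\Phi(\sigma)$ and $\Phi(\eta)$. In particular $\sigma$ is invertible.

Under Lemma \ref{End}, the same isomorphism is the clutching function of the universal local system with fibre $V$ on $S^2$, tensored with $\Psi(F)$. The monodromy of $V_x$ is the tautological element $g\in\End(V)\otimes k[\Hv]$. Each disc gives a nullhomotopy of $g-1$ over $\mathcal A$, and the clutching loop is their difference. If $\mathfrak m$ is the ideal of $1\in\Hv$, this difference is the class of $g-1$ in
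$$\End(V)\otimes H^{-1}(\mathcal A)=\End(V)\otimes\mathfrak m/\mathfrak m^2 .$$
That class is $\sum e_a\otimes\xi_a$.
\end{proof}

\begin{prop}\label{faithful}
We have $\mathfrak a=0$.
\end{prop}

\begin{proof}
\emph{Step 1: the zero weight space.} The zero weight space of $\hd$ is $X\otimes k$. Fix a regular $\lambda\in X^+$. The stabilizer of $t^\lambda$ in $G(\OO)$ has reductive quotient $T$. For $\gamma\in X^*(T)$, let $A_\gamma$ be the $T$-equivariant complex $R\Gamma(\C^\times,k)$, where $T$ acts on $\C^\times$ through $\gamma$. Regard it as an equivariant complex on $\Gr^\lambda$, and put $F_\gamma=j_{\lambda!}(\LL_\lambda\otimes A_\gamma)$. We claim that for $\mu\in X^+$,
\begin{equation}\label{claim}
\mu\in X\otimes k\text{ acts by zero on }N(F_\gamma)_\lambda\iff\langle\gamma,\mu\rangle=0\text{ in }k.
\end{equation}

Let $V$ be the Weyl module of highest weight $\mu$. The $(\lambda+\mu)$-weight space of $N(SV*F_\gamma)$ is $V_\mu\otimes N(F_\gamma)_\lambda$. By Lemma \ref{tau}, $\tau_{V,F_\gamma}$ acts on it as $\pm1\otimes\mu$. Up to shift, this weight space is also the cohomology of the stalk at $t^{\lambda+\mu}$. So the left side of \eqref{claim} says that $\eta$ vanishes on that stalk.

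Restrict $P_1$ and $P_2$ along the section $x\mapsto t^\lambda(t-x)^\mu$. On the supports, both convolution maps have a single point over each point of the section. The intermediate bundles are $(t-x)^\mu$ and $t^\lambda$ respectively. Both restrictions are thus constant on $\C$, with fibre $A_\gamma$ tensored with a shifted line.

For $x\ne0$, the two modifications at $0$ are identified by $(t-x)^\mu\in T(\OO)$, whose image in $T$ is $(-x)^\mu$. So $c$ is the action of $(-x)^{\pm\mu}$ on $A_\gamma$, tensored with an isomorphism of rank one local systems. The latter accounts for $SV$ and for the twist, and has no $H^1$-component. The former is induced by $y\mapsto(-x)^{\pm\langle\gamma,\mu\rangle}y$, which sends $d\log y$ to $d\log y\pm\langle\gamma,\mu\rangle\,d\log x$. This proves \eqref{claim}.

Choose a basis $\mu_1,\dots,\mu_l$ of $X$ consisting of dominant elements. Since $mX_*(T)\subset X$, there are $\gamma_j\in X^*(T)$ with $\langle\gamma_j,\mu_i\rangle=m\delta_{ij}$. By \eqref{claim}, $\mu_i$ acts nontrivially on $N(F_{\gamma_j})_\lambda$ exactly when $i=j$. So $\mathfrak a$ has no vector of weight zero.

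\emph{Step 2: the root spaces.} Suppose $\mathfrak a$ contains the functional $\xi$ of weight $\beta$, for a root $\beta=N_\alpha\alpha^\vee$ of $\Hv$. Then it contains $e_{-\beta}\cdot\xi$, which is a nonzero scalar times $\beta\in X\otimes k$. By Step 1, $k$ has characteristic $p>0$ and $\beta\in pX$. This forces $p=2$, so $m$ is odd and $\alpha^\vee\in2X_*(T)$. In particular the proposition holds whenever $\pi_1(G)$ has no $2$-torsion.

\emph{Step 3: the remaining case.} A root in $2X$ is long in its component. Since $\mathfrak a$ is stable under $W$, we may assume that $\beta$ is the highest root of its component. Let $M$ be the dual Weyl module of highest weight $\beta$.

Choose an isogeny $G'\to G$ of $2$-power degree such that $\pi_1(G')$ has no $2$-torsion. By \eqref{isog}, $\PP_{G'}\subset\PP_G$. By Step 2, Lemma \ref{free} applies to $G'$. So ${}^p\tau^{\ge-1}\Xi_{G'}$ is an extension of $\delta$ by the coadjoint representation for $G'$, placed in degree $-1$. Push it out along a nonzero map from that representation to $M$. We obtain $F'\in\Sph_{G'}$ such that $N(F')=k\oplus M[1]$ and the generators of the exterior algebra do not all act by zero. By Lemma \ref{tau}, $\tau_{V,F'}$ is nonzero on perverse cohomology when $V$ is faithful.

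The object $F'$ is given by a class in $\Ext^2_{G'(\OO)}(\delta,\J_*(\beta))$. The costalk of $\J_*(\beta)$ at the base point lies in degrees $\ge2$. So this group is $H^2$ of the costalk, for $G'$ and for $G$ alike. Hence $F'$ is the restriction of some $F\in\Sph_G$.

The definition of $\tau$ commutes with restriction from $G$ to $G'$. So $\tau_{V,F}$ is nonzero on $N(SV*F)$, and the action map $\hd\to M$ of $N(F)$ is nonzero. Its image contains the socle of $M$, so it is nonzero on the $\beta$-weight space. This contradicts $\xi\in\mathfrak a$.
\end{proof}

\subsection{The equivalence}

\begin{proof}[Proof of Theorem \ref{main}]
The map $\Psi(u):\Psi\Xi\to i_*k$ is adjoint to a map $i^*\Psi\Xi\to k$. Over a field, Lemma \ref{free} and Proposition \ref{faithful} show that the latter is an isomorphism. For general $k$ its cone is bounded above, has finitely generated cohomology, and vanishes over all residue fields. So it is again an isomorphism, and
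$$\RHom(\Psi\Xi,i_*V)=R\Gamma(\Hv,V).$$

For $F',F\in\Sph$, let $\Gamma(F',F)$ be the cone of
$$\RHom(F',F)\to\RHom(\Psi F',\Psi F).$$
Proposition \ref{Xi}(1) and Kempf vanishing give $\Gamma(\Xi,\J_*(\lambda))=0$ for all $\lambda$. These objects generate $\Sph$, so $\Gamma(\Xi,F)=0$ for all $F$. Since $\Sph$ is rigid and $\Psi$ is monoidal, $\Gamma(\Xi*F',F)=0$ for all $F'$ and $F$.

Let $C$ be the cone of $u$. The triangle $\Xi*F'\to F'\to C*F'$ gives, by induction,
$$\Gamma(F',F)\simeq\Gamma(C^{*r}*F',F)\qquad\text{for all }r\ge0.$$
By Proposition \ref{Xi}(2), $C\in{}^pD^{\le-2}$. Convolution is right $t$-exact and $\Psi$ is $t$-exact. So the right side lies in degrees $\ge2r-r_0$, with $r_0$ independent of $r$. Hence $\Gamma(F',F)=0$, and $\Psi$ is fully faithful. Its image contains the heart, so it is an equivalence.

By descent along $B\Gm$, the loop equivariant category is the category of homotopy fixed points of the circle on $\Sph$. Since $\Psi$ is equivariant, the second equivalence follows.
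\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), apply Theorem \ref{main} to $(G,\zeta)$ and to $(H,1)$.

In (2), the given map is \'etale at $1$. It therefore identifies $\mathcal A$ equivariantly with $k\otimes^L_{\Sym\hd}k$, which is $\Lambda$ with zero differential. The Koszul complex identifies the derived endomorphisms of the $\Lambda$-module $k$ with $\Sym(\hv[-2])$, equivariantly. The objects $i_*V$ generate $\Coh(\Loc)$, so \eqref{linear} follows.

In (3), an equivalence would give an isomorphism of graded rings
$$H^*(B\mathrm{Spin}_{12},k)\simeq H^*(\Hv,\Sym(\hv[-2])).$$
The right side surjects onto $\Sym(\hv[-2])^{\Hv}$. As $G$ is simply laced and simply connected, $\hv$ is dual to the Lie algebra of the split group $\mathrm{Spin}_{12}$ over $k$. The Chevalley restriction theorem holds for this group in characteristic $2$ \cite{ChR}. So this ring of invariants is $\Sym(X^*(T)\otimes k)^W$, with degrees doubled.

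We have $\Sym(X^*(T)\otimes k)=k[x_1,\dots,x_6,y]/(\sum x_j)$, where $y$ is the half-spin weight. The even sign changes fix the $x_j$ and translate $y$ by a group of $16$ linear forms. Let $\nu$ be the product of the $16$ translates of $y$. The symmetric group fixes $\nu$. It acts faithfully on $k[x_1,\dots,x_6]/(\sum x_j)$, where the elementary symmetric functions $c_2,\dots,c_6$ form a system of parameters with product of degrees $6!$. So the ring of invariants is $k[c_2,\dots,c_6,\nu]$. It has an indecomposable element in cohomological degree $32$.

By Quillen \cite{Q}, $H^*(B\mathrm{Spin}_{12},\mathbb F_2)$ is generated by classes of degree at most $12$ and one class of degree $64$. It therefore has no such quotient.
\end{proof}

\begin{thebibliography}{BGMRR}

\bibitem[AB]{AB} D. Arinkin, \emph{Satake equivalence via convolution} (work in progress with R. Bezrukavnikov), lecture slides, Institute for Advanced Study, 2020.

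\bibitem[BR]{BR} P. Bardsley, R. W. Richardson, \emph{\'Etale slices for algebraic transformation groups in characteristic $p$}, Proc. London Math. Soc. 51 (1985).

\bibitem[BF]{BF} R. Bezrukavnikov, M. Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).

\bibitem[BGMRR]{BGMRR} R. Bezrukavnikov, D. Gaitsgory, I. Mirkovi\'c, S. Riche, L. Rider, \emph{An Iwahori--Whittaker model for the Satake category}, J. \'Ec. polytech. Math. 6 (2019).

\bibitem[Br]{Br} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[BG]{BG} A. Braverman, D. Gaitsgory, \emph{Crystals via the affine Grassmannian}, Duke Math. J. 107 (2001).

\bibitem[CR]{CR} J. Campbell, S. Raskin, \emph{Langlands duality on the Beilinson--Drinfeld Grassmannian}, preprint, 2023.

\bibitem[ChR]{ChR} P.-E. Chaput, M. Romagny, \emph{On the adjoint quotient of Chevalley groups over arbitrary base schemes}, J. Inst. Math. Jussieu 9 (2010).

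\bibitem[DLYZ]{DLYZ} G. Dhillon, Y. W. Li, Z. Yun, X. Zhu, \emph{Endoscopy for metaplectic affine Hecke categories}, arXiv:2507.16667.

\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[FL]{FL} M. Finkelberg, S. Lysenko, \emph{Twisted geometric Satake equivalence}, J. Inst. Math. Jussieu 9 (2010).

\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[Ly]{Ly} S. Lysenko, \emph{Twisted geometric Satake equivalence: reductive case}, arXiv:1411.6782.

\bibitem[Ly2]{Ly2} S. Lysenko, \emph{Twisted Whittaker models for metaplectic groups}, arXiv:1509.02433.

\bibitem[MV]{MV} I. Mirkovi\'c, K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem[NY]{NY} D. Nadler, Z. Yun, \emph{Spectral action in Betti geometric Langlands}, Israel J. Math. 232 (2019).

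\bibitem[PY]{PY} G. Prasad, J.-K. Yu, \emph{On quasi-reductive group schemes}, J. Algebraic Geom. 15 (2006).

\bibitem[Q]{Q} D. Quillen, \emph{The mod $2$ cohomology rings of extra-special $2$-groups and the spinor groups}, Math. Ann. 194 (1971).

\bibitem[Ri]{Ri} S. Riche, \emph{Kostant section, universal centralizer, and a modular derived Satake equivalence}, arXiv:1411.3112.

\bibitem[Sa]{Sa} C. Sandvik, \emph{A Betti geometric Casselman--Shalika equivalence}, arXiv:2604.01423.

\bibitem[Si]{Si} B. Singh, \emph{Twisted Satake category}, arXiv:1211.0042.

\bibitem[To]{To} B. Totaro, \emph{Hodge theory of classifying stacks}, Duke Math. J. 167 (2018).

\end{thebibliography}

\end{document}
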